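\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ch}{Ch}

\begin{document}

\title[Wavelet bases and Sobolev spaces]{Wavelet bases on metric measure spaces, and square function theorems for first-order Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

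\begin{abstract}
Let $X$ be a complete metric space with a doubling measure and a $2$-Poincar\'e inequality. We construct an orthonormal wavelet basis of $L^2(X)$ which is an unconditional basis of the Sobolev space $M^{1,p}(X)$ for every $1\le p<\infty$. The Sobolev norm is comparable to the $L^p$ norm of a discrete square function of the wavelet coefficients. For $p\ge2$, and for all $p>1$ under a $1$-Poincar\'e inequality, $M^{1,p}(X)$ is the usual Sobolev space defined by the gradient. It follows that one self-adjoint operator maps $M^{1,p}(X)$ isomorphically onto $L^p(X)$ for all $1<p<\infty$, and that these Sobolev spaces form a complex interpolation scale. No curvature, group structure or bound on Riesz transforms is assumed. The main step is a decomposition of the Dirichlet energy along a random system of dyadic cubes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

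We carry out three tasks: (1)~we find, on a connected doubling metric space, a finite-dimensional space of Lipschitz functions that can replace the affine functions; (2)~we build an orthonormal wavelet basis adapted to that space; and (3)~we prove that, under a Poincar\'e inequality, the coefficients in this basis characterize the first-order Sobolev spaces. The third item is our main result, and the first two are tools for it.

On $\R^n$, one wavelet basis describes $L^p$, the Hardy space and the Sobolev spaces through the sizes of the coefficients alone~\cite{Me,FJ}. On spaces of homogeneous type, much of this theory is available below order one. Kairema, Li, Pereyra and Ward~\cite{KLPW} constructed Haar bases and related the dyadic product spaces $H^1$ and BMO to their continuous counterparts. The latter are defined by the H\"older continuous wavelets of Auscher and Hyt\"onen~\cite{AH}. In metric spaces Hyt\"onen and Tapiola~\cite{HT} obtained every H\"older exponent below one, which gives access to smoothness $|s|<1$; see~\cite{Di} for a recent use of their splines on spaces with a Poincar\'e inequality.

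Order one is the order of the gradient, and it is the central case in analysis on metric spaces~\cite{Ch,HKST}. Here unconditional bases are known in the presence of extra structure, for example on compact manifolds~\cite{CF} and stratified groups~\cite{Le}. Frames built from the heat kernel~\cite{CKP} describe the spaces defined by powers of the Laplacian. Identifying those with Sobolev spaces requires bounds for the Riesz transform, which can fail for large $p$, already on cones~\cite{Li}. In general spaces there is a characterization by grand maximal functions~\cite{KYZ}, with a supremum over scales in place of a square function, and there is real interpolation~\cite{Ba}. To our knowledge, neither a square function characterization nor an unconditional basis valid for all $p$ was known under doubling and Poincar\'e assumptions alone. Doubling by itself is not enough, since $M^{1,p}$ of a Cantor set can be nonseparable~\cite{Ri}.

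Two difficulties stand in the way. First, Euclidean wavelets characterize Sobolev spaces because they annihilate affine functions and are close to affine on small balls. A metric space has no affine functions. Second, affine functions are harmonic, and this makes the gradients of wavelets of different sizes almost orthogonal. Harmonic functions on a metric space need not be Lipschitz, and our substitutes for affine functions are far from harmonic. We now say how the three parts of the paper deal with these difficulties.

(1) Theorem~\ref{thm:E} provides one finite-dimensional space $E$ of Lipschitz functions that satisfies a Bernstein inequality on every small ball and approximates distance functions at all small scales. We colour the nets as in Assouad's embedding theorem~\cite{As}. The functions are then modified at each scale by a smoothed minimum, which keeps the Lipschitz constants from accumulating.

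(2) Theorem~\ref{thm:wavelets} provides Lipschitz wavelets with bounded supports, properties asked for in~\cite[Problem~6.14]{HT}. We treat only the connected case needed here. What matters for us is that the wavelets are orthogonal to $E$, and close to $E$ in Lipschitz norm on small balls. Adding functions in order to restore orthogonality is an idea of Donovan, Geronimo and Hardin~\cite{DGH}. We use it in the form of a local Naimark dilation.

(3) Each basis function $\psi$ has a scale $t_\psi\le1$ and is supported in a ball $B_\psi$ of radius $15t_\psi$. Put
\begin{equation}\label{eq:S}
 Sf:=\Big(\sum_\psi \frac{|\ip f\psi|^2}{t_\psi^2}\,\frac{1_{B_\psi}}{\mu(B_\psi)}\Big)^{1/2}.
\end{equation}
Our main result, Theorem~\ref{thm:main}, states that on a complete doubling space with a $2$-Poincar\'e inequality,
\[
 \|f\|_{M^{1,p}(X)}\simeq\|Sf\|_{L^p(X)}\qquad\text{for all }1\le p<\infty,
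\]
and that the wavelet expansion converges unconditionally in $M^{1,p}(X)$. For $p\ge2$ the left side is comparable to $\|f\|_p+\|\nabla f\|_p$. For $p=1$ it is the Hardy--Sobolev norm. The theorem applies, for instance, to complete Riemannian manifolds with volume doubling and a Poincar\'e inequality, to $\R^n$ with an $A_2$ weight, and to Laakso spaces. Corollary~\ref{cor:iso} identifies $M^{1,p}(X)$ with $L^p(X)$ for $1<p<\infty$ and gives complex interpolation. We do not treat spaces that support a Poincar\'e inequality only with an exponent larger than~$2$.

The heart of the proof is the case $p=2$, which is related to Dorronsoro's theorem~\cite{Do} on approximation by affine functions. On each dyadic cube we remove from $\nabla f$ its projection onto the gradients of the small wavelets inside the cube, much as in numerical homogenization~\cite{MP,Ow}. We approximate what remains by gradients of elements of $E$. These approximations do not form a martingale. They do belong to a family that depends rationally on a parameter, and for positive values of the parameter a telescoping identity controls them. Polynomial interpolation carries the estimate to the value we need. This device comes from the proof of the matrix Carleson embedding theorem by Culiuc and Treil~\cite{CT}. The boundaries of the cubes are handled by randomization, as in~\cite{NTV}.

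Section~\ref{sec:setup} fixes the setting and recalls the dyadic cubes. Section~\ref{sec:E} constructs $E$, and Section~\ref{sec:wavelets} constructs the wavelets. Section~\ref{sec:L2} proves the estimate for $p=2$ (Theorem~\ref{thm:L2}). Section~\ref{sec:Lp} extends it to all $p$ and draws the consequences.

\section{Sobolev spaces and systems of dyadic cubes}\label{sec:setup}

\subsection{Set-up}
Throughout, $(X,d)$ is a complete metric space with more than one point, and $\mu$ is a Borel regular measure with
\[
 0<\mu(B(x,2r))\le C_\mu\,\mu(B(x,r))<\infty .
\]
Balls are open and functions are real. We write $\Lip(f;U)$ and $\osc(f;U)$ for the Lipschitz constant and the oscillation of $f$ on $U$, and $\lip f(x):=\lim\sup_{y\to x}|f(y)-f(x)|/d(x,y)$. For a ball $B$ of radius $r$, let
\[
 \Omega(f,B):=\frac1r\fint_B|f-f_B|\,d\mu .
\]
We assume the \emph{$2$-Poincar\'e inequality}: for some $\sigma\ge1$, all balls $B$ and all Lipschitz $f$,
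\begin{equation}\label{eq:PI}
 \Omega(f,B)\le C_P\Big(\fint_{\sigma B}(\lip f)^2\,d\mu\Big)^{1/2}.
\end{equation}
Then $X$ is proper and connected~\cite{HKST}. We rescale so that $\diam X>2$. Hence for each $x$ and each $0<s\le1$ there is a point at distance exactly $s$ from $x$. Implicit constants depend only on $C_\mu$, $C_P$, $\sigma$ and $p$, unless we say otherwise.

By Cheeger's theorem~\cite{Ch} (see also~\cite[Chapter~13]{HKST}), there is a linear map $\nabla$ from locally Lipschitz functions to measurable $\R^n$-valued functions, for some $n$, such that $|\nabla f|\simeq\lip f$ almost everywhere. Here $|\cdot|$ is the Euclidean norm. We use no other property of~$\nabla$.

\subsection{Sobolev spaces}
For $1\le p<\infty$, the Haj{\l}asz space $M^{1,p}(X)$ consists of those $f\in L^p$ for which some $g\in L^p$ satisfies $|f(x)-f(y)|\le d(x,y)(g(x)+g(y))$ outside a null set. It is a Banach space with norm $\|f\|_p+\inf\|g\|_p$. If $X$ supports a $q$-Poincar\'e inequality and $p>q$, then $M^{1,p}$ coincides with the Sobolev space $N^{1,p}$ defined by upper gradients~\cite{Sh}. By~\cite{KZ}, our assumptions give such an inequality for some $q<2$.

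Let $M$ be the uncentred maximal operator, and put $f^\sharp(x):=\sup_{r>0}\Omega(f,B(x,r))$. The Sobolev--Poincar\'e inequality of~\cite[Theorem~8.7]{Ha} gives $f^\sharp\lesssim(Mg^s)^{1/s}$ for some $s<1$. Therefore
\begin{equation}\label{eq:sharp}
 \|f^\sharp\|_p\lesssim\|f\|_{M^{1,p}},\qquad1\le p<\infty.
\end{equation}

\subsection{Random dyadic cubes}
We use the following result from \cite[Theorem~5.2]{HT}, with the half-open cubes of~\cite{HK}.

\begin{thm}\label{thm:cubes}
For every sufficiently small $\Delta>0$ there is a random sequence $(\D_k)_{k\in\Z}$ of nested Borel partitions of $X$ such that, with $t_k:=\Delta^k$, each $Q\in\D_k$ satisfies
\[
 B(z_Q,t_k/5)\subseteq Q\subseteq B(z_Q,3t_k)
\]
for some point $z_Q$. There are $C,\eta>0$ such that for all $x$, $k$ and $\varepsilon>0$, outside an event of probability at most $C\varepsilon^\eta$, the ball $B(x,\varepsilon t_k)$ lies in one cube of $\D_k$.
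\end{thm}

When this exceptional event occurs we say that the ball is \emph{cut in generation $k$}. We write $\ch(Q)$ for the set of children of $Q$.

\subsection{Two standard facts}
Rounding the values of a function on a fine net gives the first lemma. The second follows from the Fefferman--Stein vector-valued maximal inequality~\cite{GLY}, applied to small powers of the terms.

\begin{lemma}\label{lem:count}
There is $n_0$ such that among any $n_0$ functions on a ball $B(z,r)$ that are $2$-Lipschitz and vanish at $z$, two differ by at most $r/100$ everywhere.
\end{lemma}

\begin{lemma}\label{lem:FS}
If $U_i\subseteq B_i$ are measurable subsets of balls with $\mu(U_i)\ge c\mu(B_i)$, then $\|(\sum a_i^21_{B_i})^{1/2}\|_p\lesssim_c\|(\sum a_i^21_{U_i})^{1/2}\|_p$ for $0<p<\infty$.
\end{lemma}

\section{A substitute for the affine functions}\label{sec:E}

This section and the next use only doubling, properness and connectedness.

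\begin{thm}\label{thm:E}
There is a space $E$ of Lipschitz functions on $X$, containing the constants and with $\dim E\lesssim1$, that has the following properties.
\begin{enumerate}
\item[(E1)] For $e\in E$, $x\in X$, $0<t\le1$ and $\Lambda\ge1$,
\[
 \Lip(e;B(x,\Lambda t))\le C_\Lambda\,t^{-1}\osc(e;B(x,t)).
\]
\item[(E2)] For $0<t\le1$ there is $s\le t$, $s\simeq t$, such that for each $x\in X$ some $e\in E$ satisfies $\Lip(e;B(x,s))\lesssim1$ and $|e-d(x,\cdot)|\le s/10$ on $B(x,s)$.
\end{enumerate}
\end{thm}

We add functions to $E$ one at a time. Their number $m$ depends only on $C_\mu$ and is specified in Section~\ref{sec:proofE}. Put $h:=1/(1000(m+1))$.

\subsection{Adding one function}\label{sec:one}
Let $V$ be a space of Lipschitz functions that contains the constants, with $\dim V\le m$. Let
\[
 L\ge1,\qquad K:=1000L^2,\qquad 0<\delta\le\min\{1/(200K),h/4\},\qquad r_k:=\delta^k.
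\]
For each $k\ge1$ let a $2r_k$-separated set of \emph{sites} be given.

We define functions $F_k$ on $X$, elements $\ell_k^x\in V$ and numbers $\lambda_k(x)>0$, for $k\in\Z$ and $x\in X$. Informally, $F_k$ differs from $\ell_k^x$ near $x$ by a function of slope at most $\lambda_k(x)$. Precisely, whenever $d:=d(x,y)<r_k/8$ we shall have
\begin{align}
 |\lambda_k(x)-\lambda_k(y)|&\le K\lambda_k(x)\,d/r_k,\label{eq:a}\\
 \Lip(\ell_k^x-\ell_k^y;B(x,r_k/8))&\le K\lambda_k(x)\,d/r_k,\label{eq:b}\\
 |(F_k-\ell_k^x)(y)-(F_k-\ell_k^x)(x)|&\le\lambda_k(x)\,d\,(1+Kd/r_k).\label{eq:c}
\end{align}
For $k\le0$ put $F_k=0$, $\ell_k^x=0$ and $\lambda_k=1$.

Let $k\ge1$ and let $z$ be a site of stage $k$. Write $r=r_k$, $W=B(z,r)$, $\lambda=\lambda_{k-1}(z)$ and $\ell=\ell_{k-1}^z$. The balls $W$ are disjoint. By \eqref{eq:a}--\eqref{eq:c} at stage $k-1$, for $x\in W$,
\begin{equation}\label{eq:W}
 |\lambda_{k-1}(x)-\lambda|\le\frac{\lambda}{100},\qquad
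 \Lip(\ell_{k-1}^x-\ell;W)\le\frac{\lambda}{100},\qquad
 \Lip(F_{k-1}-\ell;W)\le2\lambda.
\end{equation}
Call $z$ \emph{active} if there is $A\in V$ with
\begin{equation}\label{eq:test}
 \Lip(A-\ell;W)\le L\lambda,\qquad |F_{k-1}-A|\le\lambda r/50\ \text{ on }W.
\end{equation}
Outside the balls $W$ of active sites, stage $k$ changes nothing.

Suppose $z$ is active, and fix such an $A$. Take points $p_i$ with $d(p_i,z)=ir/(8(m+1))$ for $1\le i\le m+1$. Take numbers $\nu_i$ with $\sum|\nu_i|=1$ and $\sum\nu_ia(p_i)=0$ for all $a\in V$. There is a $\frac14$-Lipschitz function $w$ with $|w|\le hr$ and $w(p_i)=hr\operatorname{sign}\nu_i$. For one choice of sign, the $\frac12$-Lipschitz function
\[
 \beta:=\tfrac14\big(d(z,\cdot)-r/2\big)\pm w
\]
satisfies $|\sum\nu_i\beta(p_i)|\ge hr$. Thus $\beta$ has uniform distance at least $hr$ from $V$ on $B(z,r/4)$.

Let $\Theta$ be the $C^1$ function that equals $0$ for $s\le-1/50$, equals $s$ for $s\ge1/50$, and is quadratic in between. Then $0\le\Theta'\le1$, and $\Theta'$ is $25$-Lipschitz. On $W$ put $u:=(F_{k-1}-A-\lambda\beta)/(\lambda r)$ and $\theta:=\Theta'(u)$, and define
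\begin{gather*}
 F_k:=F_{k-1}-\lambda r\,\Theta(u),\\
 \ell_k^x:=(1-\theta(x))\ell_{k-1}^x+\theta(x)A,\qquad
 \lambda_k(x):=(1-\theta(x))\lambda_{k-1}(x)+\theta(x)\lambda/2 .
\end{gather*}
So $F_k$ is a smoothed minimum of $F_{k-1}$ and $A+\lambda\beta$. We have $u\le-1/50$ on $W\setminus B(z,3r/4)$, so nothing changes there. We have $u\ge1/50$ on $B(z,r/4)$, so
\begin{equation}\label{eq:core}
 F_k=A+\lambda\beta\quad\text{on }B(z,r/4).
\end{equation}

\begin{lemma}\label{lem:one}
Inequalities \eqref{eq:a}--\eqref{eq:c} hold for every $k$, and $\lambda_{k-1}/3\le\lambda_k\le\lambda_{k-1}$. The limit $F:=\lim F_k$ exists, and for all $k\in\Z$ and $x\in X$,
\begin{align}
 |F(x)-F_k(x)|&\le\lambda_k(x)\,r_{k+1},\label{eq:tail}\\
 \Lip(F-\ell_k^x;B(x,r_{k+1}))&\le2K\lambda_k(x).\label{eq:lipF}
\end{align}
\end{lemma}

\begin{proof}
For $x\in W$, \eqref{eq:W} shows that $\lambda_k(x)\le\lambda_{k-1}(x)$, and that $\lambda$ and $\lambda_{k-1}(x)$ are both at most $3\lambda_k(x)$.

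Let $d=d(x,y)<r/8$. We may assume that $x$ or $y$ lies in $B(z,3r/4)$ for an active $z$, since otherwise nothing has changed at either point. Then $B(x,r/8)\subseteq W$. On $W$, the function $u$ is $4L/r$-Lipschitz and $\theta$ is $100L/r$-Lipschitz. We have
\[
 \ell_k^x-\ell_k^y=(1-\theta(y))(\ell_{k-1}^x-\ell_{k-1}^y)+(\theta(x)-\theta(y))(A-\ell_{k-1}^x),
\]
and $\Lip(A-\ell_{k-1}^x;W)\le2L\lambda$. This gives \eqref{eq:b} with the constant $3K\delta+600L^2\le K$. The analogous identity for $\lambda_k$ gives \eqref{eq:a}.

Write $[g]=g(y)-g(x)$. By Taylor's formula,
\[
 \big|[F_k]-(1-\theta(x))[F_{k-1}]-\theta(x)[A+\lambda\beta]\big|\le200L^2\lambda d^2/r .
\]
Subtracting $[\ell_k^x]$ and using \eqref{eq:c} at stage $k-1$, we obtain
\[
 |[F_k-\ell_k^x]|\le\lambda_k(x)d+\big(K\delta\lambda_{k-1}(x)+200L^2\lambda\big)d^2/r,
\]
which implies \eqref{eq:c}.

Since $u\le1/5$, we have $|F_k-F_{k-1}|\le\lambda_{k-1}r_k/2$, and \eqref{eq:tail} follows. Next, $\lambda_{k-1}(x)-\lambda_k(x)\ge0.49\,\theta(x)\lambda$. So every change in $\ell^x$ is paid for by a decrease in $\lambda(x)$:
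\begin{equation}\label{eq:pay}
 \Lip(\ell_k^x-\ell_{k-1}^x;B(x,r_k/8))\le5L\big(\lambda_{k-1}(x)-\lambda_k(x)\big).
\end{equation}
Finally, let $x\ne y$ lie in $B(x_0,r_{k+1})$, and choose $l\ge k$ with $r_{l+1}/8\le d(x,y)<r_l/8$. Write
\[
 F-\ell_k^{x_0}=(F-F_l)+(F_l-\ell_l^x)+(\ell_l^x-\ell_k^x)+(\ell_k^x-\ell_k^{x_0}).
\]
Estimate the four increments between $x$ and $y$ by \eqref{eq:tail}, \eqref{eq:c}, the telescoping sum of \eqref{eq:pay}, and \eqref{eq:b}, respectively. By \eqref{eq:a}, the total is at most $2K\lambda_k(x_0)d(x,y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E}}\label{sec:proofE}
For odd $k\ge1$, take a maximal $r_k/100$-separated set. Split it into $n_1$ classes, each $2r_k$-separated, where $n_1$ depends only on $C_\mu$. Put $m:=n_0n_1$, with $n_0$ from Lemma~\ref{lem:count}, and assign $n_0$ of the indices $1,\dots,m$ to each class. At odd stages, the sites for the index $j$ are the points of its class. At even stages all indices have the same sites, namely a maximal $2r_k$-separated set.

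Let $E_0$ be the constants. Given $E_{j-1}$, apply Section~\ref{sec:one} with $V=E_{j-1}$ and a parameter $L=L_j$, and call the resulting function $F^j$. Put $E_j:=E_{j-1}+\R F^j$ and $E:=E_m$. The $L_j$ will not depend on $\delta$, so we can choose $\delta$ last.

We claim that for each site $z$ of an even stage $k\ge2$, and each $i\ge1$,
\begin{equation}\label{eq:bern}
 \Lip(e;B(z,r_{k-i+1}))\le C_{j,i}\,r_k^{-1}\osc(e;B(z,r_k)),\qquad e\in E_j,
\end{equation}
where $C_{j,i}$ depends only on $i,m,L_1,\dots,L_j$. This holds with $C_{0,i}=0$. We take
\[
 L_1:=1,\qquad L_j:=\max\{10C_{j-1,1},\,2000L_{j-1}^2\}.
\]

Assume \eqref{eq:bern} for $j-1$, and use the notation of Section~\ref{sec:one} for the index $j$. We first check that $F_k$ has uniform distance at least $h\lambda r$ from $E_{j-1}$ on $W$. For active $z$ this follows from \eqref{eq:core}. Suppose $z$ is not active, so that $F_k=F_{k-1}$ on $W$, and let $A\in E_{j-1}$. If $\Lip(A-\ell;W)\le L\lambda$, then the second condition in \eqref{eq:test} fails. Otherwise $\osc(A-\ell;W)\ge10\lambda r$ by \eqref{eq:bern}, whereas $\osc(F_{k-1}-\ell;W)\le4\lambda r$. In both cases the distance is at least $h\lambda r$.

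By Lemma~\ref{lem:one}, the function $G:=(F^j-\ell_{k-i}^z)/\lambda$ has distance at least $hr/2$ from $E_{j-1}$ on $W$, and it is $3^iK$-Lipschitz on $B(z,r_{k-i+1})$. Write $e=a+cG$ with $a\in E_{j-1}$. Then $|c|hr\le\osc(e;W)$. This bounds both the Lipschitz constant of $cG$ and $\osc(a;W)$, and the inductive hypothesis for $a$ proves \eqref{eq:bern}.

Given $x$ and $t\le1$, let $k\ge2$ be the least even number with $3r_k\le t$. Then $r_k\simeq t$, and $B(x,t)$ contains $B(z,r_k)$ for some site $z$. So \eqref{eq:bern} with a suitable $i$ gives (E1).

For (E2), let $k\ge1$ be the least odd number with $s:=r_k/5\le t$. Let $z$ be a point of the net with $d(x,z)<r_k/100$. For each of the $n_0$ indices $j$ in the class of $z$, the function $G_j^-:=(F_{k-1}-\ell)/\lambda$ formed for that index is $2$-Lipschitz on $W$. By Lemma~\ref{lem:count}, there are $i<j$ such that $G_i^-$ and $G_j^-$ differ by at most $r/100$, up to a constant.

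Suppose $z$ is not active for $i$. Then the function $G_i:=(F^i-\ell)/\lambda\in E_{j-1}$, formed for the index $i$, is within $2\delta r$ of $G_i^-$ on $W$. It is $L_j$-Lipschitz there by \eqref{eq:lipF}. So, for the index $j$, the function $A=\ell+\lambda G_i+\text{const}$ satisfies \eqref{eq:test}.

Hence $z$ is active for some index $j$. For that index put $e:=4(F^j-A)/\lambda+r/2$. Then $\Lip(e;W)\lesssim1$. By \eqref{eq:core} and \eqref{eq:tail}, $|e-d(z,\cdot)|\le(4h+8\delta)r\le r/100$ on $B(z,r/4)\supseteq B(x,s)$. This proves (E2). \qed

\section{Construction of the wavelets, and completeness}\label{sec:wavelets}

For a ball $B$, put $[g]_B:=\inf_{e\in E}\Lip(g-e;B)$. The norm
\[
 \|g\|_{(r)}:=\sup|g|+r\Lip(g;X)+\sup_{x\in X,\ 0<t\le r}r\,(r/t)^{1/2}\,[g]_{B(x,t)}
\]
plays the role of a $C^{1,1/2}$ norm at scale $r$.

\begin{thm}\label{thm:wavelets}
There are $\Delta>0$, small enough for Theorem~\ref{thm:cubes}, and families of functions $\Phi_k$ and $\Psi_k$, $k\ge0$, with the following properties. Put $t_k:=\Delta^k$.
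\begin{enumerate}
\item[(i)] Each $\psi\in\Phi_k\cup\Psi_k$ has a centre $y_\psi$, is supported in $B_\psi:=B(y_\psi,15t_k)$, and satisfies $\|\psi\|_{(t_k)}\lesssim\mu(B_\psi)^{-1/2}$. Boundedly many of these functions have their centres in any given ball of radius $t_k$.
\item[(ii)] The family $\Phi_k$ is orthonormal, and $P_kf:=\sum_{\varphi\in\Phi_k}\ip f\varphi\varphi$ satisfies $P_ke=e$ for all $e\in E$.
\item[(iii)] We have $P_{k+1}f-P_kf=\sum_{\psi\in\Psi_k}\ip f\psi\psi$, and $\Phi_0\cup\bigcup_{k\ge0}\Psi_k$ is an orthonormal basis of $L^2(X)$.
\end{enumerate}
\end{thm}

The sums here are locally finite, so they make sense for $f\in L^1_{\rm loc}$. We call the elements of $\Psi_k$ the \emph{wavelets of level $k$}. By (ii) and (iii) they are orthogonal to $E$. We set $t_\psi:=t_k$ for $\psi\in\Psi_k$ and $t_\psi:=1$ for $\psi\in\Phi_0$. Subtracting a constant from $f$ gives the following estimates, for $\psi\in\Psi_k$ and $0<t\le t_k$:
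\begin{gather}
 |\ip f\psi|\lesssim t_k\,\mu(B_\psi)^{1/2}\,\Omega(f,B_\psi),\label{eq:coef}\\
 \Lip(P_kf;B(x,6t_k))+(t_k/t)^{1/2}[P_kf]_{B(x,t)}\lesssim\Omega(f,B(x,40t_k)).\label{eq:Pk}
\end{gather}

\subsection{Smooth functions}
Call $g$ \emph{$r$-smooth}, with constant $C$, if on every ball of radius $r/C$ it has the form $\chi(e_1,\dots,e_n)$, where $n\le C$, $\|\chi\|_{C^2(\R^n)}\le C$, and the $e_i\in E$ satisfy $|e_i|\le C$ and have Lipschitz constant at most $C/r$ on that ball. This class is stable under $C^2$ functions of boundedly many of its members, with a change of constant. By Taylor's formula, an $r$-smooth function satisfies
\begin{equation}\label{eq:taylor}
 \|g\|_{(r)}\lesssim1,\qquad [g]_{B(x,t)}\lesssim t/r^2\quad\text{for all }t>0.
\end{equation}

For $x\in X$ and $0<r\le1$ there is an $r$-smooth function $b_{x,r}$ with
\[
 1_{B(x,r)}\le b_{x,r}\le1_{B(x,2r)}.
\]
Indeed, take $s\simeq r$ from (E2), and cover $B(x,r)$ by boundedly many balls $B(x_i,0.3s)$ centred in it. Let $e_i$ be given by (E2) at $x_i$. Let $\chi$ be a smooth cutoff, equal to $1$ up to $0.4$ and to $0$ from $0.6$ on. Then $b_i:=\chi(e_i/s)1_{B(x_i,s)}$ equals $1$ on $B(x_i,0.3s)$ and vanishes outside $B(x_i,0.7s)$, so it is $s$-smooth. Take $b_{x,r}:=1-\prod(1-b_i)$.

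\subsection{From one scale to the next}
Fix a maximal $r$-separated set $\{x_\alpha\}$ for each $r=t_k$. A \emph{scaling system at scale $r$, with constant $C_1$}, is an orthonormal family $\varphi_{\alpha,i}$, $1\le i\le\dim E$, such that:
\begin{itemize}
\item $\varphi_{\alpha,i}$ vanishes outside $B(x_\alpha,6r)$;
\item $\|\varphi_{\alpha,i}\|_{(r)}\le C_1\mu(B(x_\alpha,r))^{-1/2}$;
\item the associated projection fixes every element of $E$.
\end{itemize}

\begin{lemma}\label{lem:step}
There is $C_1$ such that the following holds for all small $\Delta$, and $r=t_k$. Let $V'$ be either $L^2(X)$ or the closed span of a scaling system at scale $r'=\Delta r$ with constant $C_1$. Then $V'$ contains a scaling system at scale $r$ with constant $C_1$. In the second case, its orthogonal complement in $V'$ has an orthonormal basis satisfying Theorem~\ref{thm:wavelets}\textup{(i)}, with constants depending on $\Delta$.
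\end{lemma}

\begin{proof}
Until the last paragraph, implicit constants are independent of $C_1$ and $\Delta$. Let $P$ be the projection onto $V'$. It enlarges supports by at most $12r'$.

\emph{Step 1. If $g$ is $r$-smooth, then $\|Pg-g\|_{(r)}\lesssim C_1\Delta^{1/2}$.} By \eqref{eq:taylor}, on $B(x,13r')$ we can write $g=e+\rho$ with $e\in E$, $|\rho|\lesssim\Delta^2$ and $\Lip\rho\lesssim\Delta/r$. Then $Pg-g=P\rho-\rho$ on $B(x,r')$. It follows that $|Pg-g|\lesssim C_1\Delta^2$ and $\Lip(Pg-g;X)\lesssim C_1\Delta/r$. For $t\le r'$ it also follows that
\[
 [Pg-g]_{B(x,t)}\lesssim C_1(\Delta/r)(t/r')^{1/2}=C_1\Delta^{1/2}r^{-1}(t/r)^{1/2}.
\]
For $r'\le t\le r$ the Lipschitz bound gives the same estimate. We take $\Delta$ so small, depending on $C_1$, that $\|Pg-g\|_{(r)}\le1/2$ for all the $r$-smooth functions used below.

\emph{Step 2. The defect.} Put $s_\alpha:=b_{x_\alpha,r}/\sum_\gamma b_{x_\gamma,r}$. These functions form an $r$-smooth partition of unity, and $s_\alpha\gtrsim1$ on $B(x_\alpha,r)$. Let $\Hh_\alpha$ be $E$ with the norm of $L^2(s_\alpha\mu)$.

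By (E1), the supremum of $|e|$ and $r$ times its Lipschitz constant on $B(x_\alpha,10r)$ are controlled by $\sup_{B(x_\alpha,r/2)}|e|$. Consequently $|e|$ is comparable to this supremum on a ball of radius $\simeq r$ inside $B(x_\alpha,r)$. So $\Hh_\alpha$ is a Hilbert space, and $\mu(B(x_\alpha,r))^{1/2}s_\alpha e$ is $r$-smooth for every unit vector $e\in\Hh_\alpha$.

For $\mathbf e=(e_\alpha)\in\Hh:=\bigoplus\Hh_\alpha$, define
\[
 I\mathbf e:=P\Big(\sum_\alpha s_\alpha e_\alpha\Big),\qquad T_\gamma\mathbf e:=e_\gamma-I\mathbf e\in L^2(s_\gamma\mu).
\]
Expanding the squares and using $\sum s_\gamma=1$ gives
\begin{equation}\label{eq:defect}
 \|\mathbf e\|^2=\|I\mathbf e\|_2^2+\sum_\gamma\|T_\gamma\mathbf e\|^2 .
\end{equation}
The operator $T_\gamma$ depends only on the $e_\alpha$ with $d(x_\alpha,x_\gamma)<5r$. Let $n_2$ bound the number of these $\alpha$. Then $T_\gamma$ has rank at most $n_2\dim E$.

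\emph{Step 3. Storing the defect.} Let $N:=(2n_2+1)\dim E$. Take points $p_i$ with $d(p_i,x_\gamma)=ir/(8N)$ for $1\le i\le N$. For small $\Delta$, the functions $Pb_{p_i,r/(64N)}$ have disjoint supports in $B(x_\gamma,r/4)$, and each is at least $1/2$ on a ball of radius $\simeq r$. So they span an $N$-dimensional space $Y_\gamma\subseteq V'$ on which
\[
 \|g\|_{(r)}\lesssim\mu(B(x_\gamma,r))^{-1/2}\|g\|_2 .
\]
The elements of $Y_\gamma$ that are orthogonal to all the spaces $s_\alpha E$ form a subspace of dimension at least $(n_2+1)\dim E$. Choose isometries $R_\gamma$ from the range of $T_\gamma$, and $J'_\gamma$ from $\Hh_\gamma$, into this subspace, with orthogonal ranges. Define
\[
 J\mathbf e:=I\mathbf e+\sum_\gamma R_\gamma T_\gamma\mathbf e,\qquad J'\mathbf e:=\sum_\gamma J'_\gamma e_\gamma .
\]
By \eqref{eq:defect}, $J$ and $J'$ are isometries from $\Hh$ into $V'$ with orthogonal ranges.

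Let the $\varphi_{\alpha,i}$ be the images under $J$ of an orthonormal basis of $\Hh_\alpha$. They vanish outside $B(x_\alpha,6r)$. They satisfy $\|\varphi_{\alpha,i}\|_{(r)}\le C_0\mu(B(x_\alpha,r))^{-1/2}$ with $C_0$ independent of $C_1$, and we choose $C_1:=C_0$. All the operators above are local, so we may apply them to the constant sequence $e_\alpha=e\in E$. For it $I\mathbf e=e$ and $T_\gamma\mathbf e=0$. Thus $e$ is a locally finite combination of the $\varphi_{\alpha,i}$, and we have a scaling system.

\emph{Step 4. The complement.} Assign each function of the finer system to a point $x_\gamma$ nearest to its centre. This splits $V'$ into orthogonal blocks $V'_\gamma\supseteq Y_\gamma$, supported in $B(x_\gamma,2r)$ and of dimension at most $C(\Delta)$. The operator
\[
 U:=\mathrm{id}-(J-J')(J-J')^*
\]
is an orthogonal reflection of $V'$ that exchanges $J\Hh$ and $J'\Hh$. Applying $U$ to orthonormal bases of the spaces $V'_\gamma\ominus J'_\gamma\Hh_\gamma$ therefore gives an orthonormal basis of $V'\ominus J\Hh$. Its members vanish outside $B(x_\gamma,14r)$. Each is a combination of at most $C(\Delta)$ functions of the finer system, with coefficients of modulus at most one. This gives (i).
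\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wavelets}]
Start from $V'=L^2(X)$ at scale $t_N$, and apply Lemma~\ref{lem:step} repeatedly up to scale $t_0$. This gives $\Phi_k$ for $k\le N$ and $\Psi_k$ for $k<N$. The bounds and the index sets do not depend on $N$. By the Arzel\`a--Ascoli theorem, all these functions converge uniformly along a subsequence $N\to\infty$. The bounds in (i) survive because $E$ is finite-dimensional. The orthogonality relations and the identities in (ii) and (iii) survive because they are locally finite. Finally, $P_k1=1$ gives $|P_kf-f|\lesssim t_k\Lip(f;X)$. So $P_kf\to f$ in $L^2$ for compactly supported Lipschitz $f$, and the system is complete.
\end{proof}

\section{Dyadic structure of the Dirichlet energy}\label{sec:L2}

For a finite linear combination $f$ of wavelets, put
\[
 \B_l:=t_l^{-2}\sum_{\psi\in\Psi_l}\ip f\psi^2,\qquad \B=\B(f):=\sum_{l\ge0}\B_l .
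\]

\begin{thm}\label{thm:L2}
For every finite linear combination $f$ of wavelets, $\|\nabla f\|_2^2\simeq\B(f)$.
\end{thm}

On a single level this is easy. By bounded overlap, \eqref{eq:coef} and \eqref{eq:PI}, for $\psi\in\Psi_l$ and Lipschitz $v$,
\begin{equation}\label{eq:level}
 \Big\|\sum_{\psi\in\Psi_l}|c_\psi||\nabla\psi|\Big\|_2^2\lesssim t_l^{-2}\sum_{\psi\in\Psi_l}c_\psi^2,\qquad
 t_l^{-2}\ip v\psi^2\lesssim\int_{\sigma B_\psi}|\nabla v|^2\,d\mu .
\end{equation}
The rest of the section deals with the interaction between levels.

\subsection{Projections attached to the cubes}
Let $\D=\bigcup_{k\ge0}\D_k$ be the random system of Theorem~\ref{thm:cubes}. Fix $\kappa\in(0,1/5)$ so that a ball of radius $3\kappa t_k$ is cut in generation $k$ with probability at most $1/2$. Then fix $j_0\ge1$ with $40\sigma\Delta^{j_0-1}\le\kappa$.

For $Q\in\D_k$ we work in $L^2(Q;\R^n)$, with norm $\|\cdot\|_Q$. Let
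\[
 R_Q:=\{\nabla e|_Q:e\in E\},\qquad
 \W_Q:=\overline{\operatorname{span}}\{\nabla\psi:\psi\in\Psi_l,\ l\ge k+j_0,\ B_\psi\subseteq Q\}.
\]
Then $\dim R_Q\le m$. If $Q'\in\ch(Q)$, then $R_Q$ restricts into $R_{Q'}$, and $\W_{Q'}\subseteq\W_Q$. Let $\Pi_Q$ be the orthogonal projection onto $\W_Q$. The following are orthogonal projections as well:
\[
 \Gamma_Q:=\mathrm{id}-\Pi_Q,\qquad
 N_Q:=\Pi_Q-\sum_{Q'\in\ch(Q)}\Pi_{Q'},\qquad
 \Gamma_Q^+:=\sum_{Q'\in\ch(Q)}\Gamma_{Q'}=\Gamma_Q+N_Q .
\]

\begin{lemma}\label{lem:coercive}
There is $\tau\in(0,1)$ such that $\|\Gamma_Qu\|_Q^2\ge\tau\|u\|_Q^2$ for all $Q\in\D$ and $u\in R_Q$.
\end{lemma}

\begin{proof}
Let $e\in E$, let $l=k+j_0$, and let $w$ be a finite combination of wavelets of levels at least $l$. Then $P_l(e-w)=e$. Since $B(z_Q,40\sigma t_l)\subseteq Q$, estimates \eqref{eq:Pk} and \eqref{eq:PI} give
\[
 \Lip(e;B(z_Q,t_l))\lesssim\mu(Q)^{-1/2}\|\nabla(e-w)\|_Q .
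\]
By (E1) the same bound holds on $B(z_Q,3t_k)$. Hence $\|\nabla e\|_Q\lesssim\|\nabla e-\nabla w\|_Q$.
\end{proof}

\subsection{An embedding lemma}
Let $g,g'\in L^2(X;\R^n)$. For $s\ge-1$ and $v\in R_Q$, put
\[
 \mathcal J_Q^s(v):=\|v-g\|_Q^2+s\|\Pi_Q(v-g')\|_Q^2 .
\]
By Lemma~\ref{lem:coercive}, this functional has a unique minimizer $v_Q^s\in R_Q$. We need the value $s=-1$, and write $v_Q:=v_Q^{-1}$.

\begin{lemma}\label{lem:embed}
We have
\[
 \sum_{Q\in\D}\Big(\|N_Q(v_Q-g')\|_Q^2+\sum_{Q'\in\ch(Q)}\|\Gamma_{Q'}(v_{Q'}-v_Q)\|_{Q'}^2\Big)\lesssim\|g\|_2^2+\|g'\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal V_Q^s$ be the minimum of $\mathcal J_Q^s$. For $v\in R_Q$,
\begin{equation}\label{eq:split}
 \mathcal J_Q^s(v)=\sum_{Q'\in\ch(Q)}\mathcal J_{Q'}^s(v)+s\|N_Q(v-g')\|_Q^2 .
\end{equation}
First let $s\ge1$. Taking $v=v_Q^s$ gives $s\|N_Q(v_Q^s-g')\|_Q^2\le\mathcal V_Q^s-\sum_{Q'}\mathcal V_{Q'}^s$. Also $0\le\mathcal V_Q^s\le\|g\|_Q^2+s\|g'\|_Q^2$. The sum over $Q$ telescopes, so
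\begin{equation}\label{eq:positive}
 \sum_{Q\in\D}\|N_Q(v_Q^s-g')\|_Q^2\le\|g\|_2^2+\|g'\|_2^2,\qquad s\ge1 .
\end{equation}

Now fix $Q$, and let $A$ be the compression of $\Pi_Q$ to $R_Q$. Then $0\le A\le1-\tau$. The minimizer solves $(\mathrm{id}+sA)v_Q^s=a+sb$, where $a,b\in R_Q$ do not depend on $s$. Put $q(s):=\det(\mathrm{id}+sA)$. By Cramer's rule,
\[
 s\longmapsto q(s)\,N_Q(v_Q^s-g')
\]
is a vector-valued polynomial of degree at most $m$. We have $q(-1)\ge\tau^m$, and $0<q(s)\le(1+s)^m$ for $s\ge1$. Lagrange interpolation at $s=1,\dots,m+1$ yields
\[
 \|N_Q(v_Q-g')\|_Q\lesssim\sum_{s=1}^{m+1}\|N_Q(v_Q^s-g')\|_Q ,
\]
with a constant depending only on $m$ and $\tau$. Together with \eqref{eq:positive}, this bounds the first sum in the lemma.

Finally, $\mathcal J_{Q'}^{-1}(v)=\mathcal V_{Q'}^{-1}+\|\Gamma_{Q'}(v-v_{Q'})\|_{Q'}^2$ for $v\in R_{Q'}$. So \eqref{eq:split} with $s=-1$ and $v=v_Q$ reads
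\[
 \sum_{Q'}\|\Gamma_{Q'}(v_{Q'}-v_Q)\|_{Q'}^2=\mathcal V_Q^{-1}-\sum_{Q'}\mathcal V_{Q'}^{-1}+\|N_Q(v_Q-g')\|_Q^2 .
\]
Lemma~\ref{lem:coercive} gives $|\mathcal V_Q^{-1}|\lesssim\|g\|_Q^2+\|g'\|_Q^2$. Summing over finitely many generations and passing to the limit bounds the second sum.
\end{proof}

\subsection{The boundaries of the cubes}
From now on $f$ is a finite combination of wavelets and $g:=\nabla f$. Let $\B_{l,k}$ be the part of $\B_l$ coming from those $\psi$ for which $B_\psi$ is cut in generation $k+1$. Define
\[
 Z:=\B+\sum_{k\ge0}\sum_{l>k}(l-k)^2\B_{l,k},\qquad
 a_Q:=\inf_{u\in R_Q}\|\Gamma_Q^+(g-u)\|_Q .
\]
By Theorem~\ref{thm:cubes}, $\mathbb E\,\B_{l,k}\lesssim\Delta^{\eta(l-k)}\B_l$, and therefore
\begin{equation}\label{eq:EZ}
 \mathbb EZ\lesssim\B .
\end{equation}

\begin{lemma}\label{lem:boundary}
For every realization of $\D$,
\[
 \sum_{Q\in\D}a_Q^2+\sum_{Q\in\D_0}\|\Gamma_Qg\|_Q^2\lesssim Z,\qquad
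 \lim_{k\to\infty}\sum_{Q\in\D_k}\dist(g,R_Q)^2=0 ,
\]
where the distance is taken in $L^2(Q;\R^n)$.
\end{lemma}

\begin{proof}
Let $f_l$ be the part of $f$ of level $l$. Let $Q\in\D_k$ and $l<k$. Boundedly many $\psi\in\Psi_l$ have supports meeting $B(z_Q,3t_k)$. For each of them, $Q\subseteq2B_\psi$ and
\[
 \dist(\nabla\psi,R_Q)^2\lesssim\Delta^{k-l}\,t_l^{-2}\,\mu(Q)/\mu(B_\psi)
\]
by Theorem~\ref{thm:wavelets}(i). Hence
\begin{equation}\label{eq:coarse}
 \sum_{Q\in\D_k}\dist(\nabla f_l,R_Q)^2\lesssim\Delta^{k-l}\B_l .
\end{equation}
By \eqref{eq:level} this also holds for $k\le l\le k+j_0$. The limit in the lemma follows at once.

Fix $k$, and split $f$ into three parts: the levels $l\le k+j_0$, the wavelets of higher level whose balls are not cut in generation $k+1$, and the rest. Each $\Gamma_Q^+$ with $Q\in\D_k$ annihilates the gradient of the second part. So \eqref{eq:coarse} and \eqref{eq:level} give
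\[
 \Big(\sum_{Q\in\D_k}a_Q^2\Big)^{1/2}\lesssim\sum_{l\le k+j_0}\Delta^{(k-l)/2}\B_l^{1/2}+\sum_{l>k+j_0}\B_{l,k}^{1/2}.
\]
Square, apply the Cauchy--Schwarz inequality to both sums, and sum over $k$. For $k=0$ the same estimate holds with $u=0$, and $\|\Gamma_Qg\|_Q\le\|\Gamma_Q^+g\|_Q$.
\end{proof}

\subsection{Proof that $\|\nabla f\|_2^2\lesssim\B$}
Apply Lemma~\ref{lem:embed} with $g'=0$. The minimizer satisfies
\begin{equation}\label{eq:moments}
 \ip{\Gamma_Qv_Q}{u}_Q=\ip gu_Q\qquad\text{for all }u\in R_Q,
\end{equation}
and $\|v_Q\|_Q\lesssim\|g\|_Q$. Let $\omega_k$ be the field equal to $\Gamma_Qv_Q$ on each $Q\in\D_k$. On $Q$,
\[
 \omega_{k+1}-\omega_k=N_Qv_Q+\sum_{Q'\in\ch(Q)}\Gamma_{Q'}(v_{Q'}-v_Q),
\]
so $\sum_k\|\omega_{k+1}-\omega_k\|_2^2\lesssim\|g\|_2^2$. On $Q$ this difference lies in the range of $\Gamma_Q^+$, and it is orthogonal to $R_Q$ by \eqref{eq:moments}. Therefore
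\[
 |\ip{\omega_{k+1}-\omega_k}{g}_Q|\le\|\omega_{k+1}-\omega_k\|_Q\,a_Q .
\]
Similarly $|\ip{\omega_0}g_Q|\lesssim\|g\|_Q\|\Gamma_Qg\|_Q$ for $Q\in\D_0$. By \eqref{eq:moments} again, $|\ip{g-\omega_k}g_Q|\lesssim\|g\|_Q\dist(g,R_Q)$ for $Q\in\D_k$. Lemma~\ref{lem:boundary} now gives
\[
 \|g\|_2^2=\ip{\omega_0}g+\sum_{k\ge0}\ip{\omega_{k+1}-\omega_k}g\lesssim\|g\|_2\,Z^{1/2}.
\]
So $\|g\|_2^2\lesssim Z$ for every realization, and \eqref{eq:EZ} finishes the proof. \qed

\subsection{Proof that $\B\lesssim\|\nabla f\|_2^2$}
Now apply Lemma~\ref{lem:embed} with $g'=g$, so that $v_Q$ minimizes $\|\Gamma_Q(g-v)\|_Q$. Let $\rho_k$ be the field equal to $\Gamma_Q(g-v_Q)$ on each $Q\in\D_k$. On $Q$ it is orthogonal to both $R_Q$ and $\W_Q$. Also $\|\rho_k\|_Q\le a_Q$, and
\[
 \rho_{k+1}-\rho_k=N_Q(g-v_Q)-\sum_{Q'\in\ch(Q)}\Gamma_{Q'}(v_{Q'}-v_Q)\quad\text{on }Q.
\]
Hence
\begin{equation}\label{eq:rho}
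 \sum_k\|\rho_k\|_2^2\lesssim Z,\qquad\sum_k\|\rho_{k+1}-\rho_k\|_2^2\lesssim\|g\|_2^2 .
\end{equation}
On $Q$, the field $\rho_k$ is an $L^2$ limit of gradients of functions
\begin{equation}\label{eq:v}
 v=f-e-w,
\end{equation}
where $e\in E$ and $w$ is a finite combination of wavelets of levels at least $k+j_0$.

Let $\chi_Q\colon X\to[0,1]$ be a $(\kappa t_k)^{-1}$-Lipschitz function that vanishes where $\dist(x,X\setminus Q)\le\kappa t_k$, and equals $1$ where this distance is at least $2\kappa t_k$. The next lemma shows that the orthogonality relations force $\rho_k$ to be small inside $Q$.

\begin{lemma}\label{lem:interior}
For $Q\in\D_k$ and every integer $J\ge j_0$, with a constant independent of $J$,
\[
 \int\chi_Q|\rho_k|^2\,d\mu\lesssim\Delta^{J/2}\|\rho_k\|_Q^2+\|\rho_{k+2J}-\rho_k\|_Q\|\rho_k\|_Q .
\]
\end{lemma}

\begin{proof}
Let $v$ be as in \eqref{eq:v}, and put $l=k+J$ and $\chi=\chi_Q$. The function $v-P_lv$ is a finite sum $\sum c_\psi\psi$ over levels at least $l$. Put $w':=\sum\chi(y_\psi)c_\psi\psi$. Then $\nabla w'\in\W_Q$, and
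\[
 \chi\nabla(v-P_lv)-\nabla w'=\sum(\chi-\chi(y_\psi))\,c_\psi\nabla\psi .
\]
Only those $\psi$ for which $B_\psi$ meets $\{\chi\ne0\}$ contribute, and for them $\sigma B_\psi\subseteq Q$. By \eqref{eq:level}, the level $l'$ contributes $\lesssim\Delta^{l'-k}\|\nabla v\|_Q$ to the $L^2$ norm. The total is $\lesssim\Delta^J\|\nabla v\|_Q$.

Next let $Q'\in\D_{k+2J}$ meet $\{\chi\ne0\}$. The ball $B(z_{Q'},40\sigma t_l)$ lies in $Q$. Let $A_{Q'}^2$ be the average of $|\nabla v|^2$ over it. By doubling, $\sum_{Q'}\mu(Q')A_{Q'}^2\lesssim\|\nabla v\|_Q^2$. By \eqref{eq:Pk} and \eqref{eq:PI}, there is $e'\in E$ such that, almost everywhere on $Q'$,
\[
 |\nabla P_lv|\lesssim A_{Q'},\qquad|\nabla P_lv-\nabla e'|\lesssim\Delta^{J/2}A_{Q'}.
\]
Let $u$ equal $\chi(z_{Q'})\nabla e'$ on each such $Q'$, and zero elsewhere. Since $\chi$ oscillates by $\lesssim\Delta^{2J}$ on $Q'$, we conclude that
\[
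 \|\chi\nabla v-\nabla w'-u\|_Q\lesssim\Delta^{J/2}\|\nabla v\|_Q,\qquad\|u\|_Q\lesssim\|\nabla v\|_Q .
\]
Now $\rho_k$ is orthogonal to $\nabla w'$, and $\rho_{k+2J}$ is orthogonal to $u$. Therefore
\[
 |\ip{\rho_k}{\chi\nabla v}_Q|\lesssim\big(\Delta^{J/2}\|\rho_k\|_Q+\|\rho_{k+2J}-\rho_k\|_Q\big)\|\nabla v\|_Q .
\]
Let $\nabla v$ tend to $\rho_k$ in $L^2(Q;\R^n)$.
\end{proof}

Call a wavelet $\psi$ of level $k+j_0-1$, $k\ge0$, \emph{good} if $B(y_\psi,3\kappa t_k)$ is not cut in generation $k$. This has probability at least $1/2$. If $\psi$ is good, then $\chi_Q=1$ on $\sigma B_\psi$ for some $Q\in\D_k$. Moreover $\ip f\psi=\ip v\psi$ for every $v$ in \eqref{eq:v}. So \eqref{eq:level} gives, in the limit,
\[
 t_\psi^{-2}\ip f\psi^2\lesssim\int_{\sigma B_\psi}\chi_Q|\rho_k|^2\,d\mu .
\]
By bounded overlap, Lemma~\ref{lem:interior} and \eqref{eq:rho},
\[
 \sum_{\psi\text{ good}}t_\psi^{-2}\ip f\psi^2\lesssim\Delta^{J/2}Z+J\|g\|_2Z^{1/2}.
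\]
Take expectations and use \eqref{eq:EZ}. The levels below $j_0-1$ contribute $\lesssim\|g\|_2^2$, by \eqref{eq:level}. We obtain
\[
 \B\lesssim\|g\|_2^2+\Delta^{J/2}\B+J\|g\|_2\B^{1/2}.
\]
Since $\B$ is finite, a large fixed $J$ gives $\B\lesssim\|g\|_2^2$. This completes the proof of Theorem~\ref{thm:L2}. \qed

\section{Square function theorems for $M^{1,p}(X)$}\label{sec:Lp}

Let $\Psi:=\Phi_0\cup\bigcup_{k\ge0}\Psi_k$, and define $Sf$ by \eqref{eq:S}, with the sum over $\psi\in\Psi$.

\begin{thm}\label{thm:main}
Let $(X,d,\mu)$ be a complete doubling metric measure space that supports the $2$-Poincar\'e inequality~\eqref{eq:PI}, and let $1\le p<\infty$. A locally integrable function $f$ belongs to $M^{1,p}(X)$ if and only if $Sf\in L^p(X)$, and
\[
 \|f\|_{M^{1,p}}\simeq\|Sf\|_p .
\]
The orthonormal basis $\Psi$, which does not depend on $p$, is an unconditional basis of $M^{1,p}(X)$. The same statements hold for $N^{1,p}(X)$ if $p\ge2$, and if $p>q\ge1$ and $X$ supports a $q$-Poincar\'e inequality.
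\end{thm}

\begin{cor}\label{cor:iso}
The positive self-adjoint operator on $L^2(X)$ defined by $T\psi:=t_\psi^{-1}\psi$, $\psi\in\Psi$, gives an isomorphism of $M^{1,p}(X)$ onto $L^p(X)$ for every $1<p<\infty$. Consequently, after complexification,
\[
 [M^{1,p_0}(X),M^{1,p_1}(X)]_\theta=M^{1,p}(X),\qquad\frac1p=\frac{1-\theta}{p_0}+\frac\theta{p_1},
\]
for $1<p_0,p_1<\infty$ and $0<\theta<1$.
\end{cor}

We deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:L2} by stopping arguments in the style of Burkholder and Gundy~\cite{BG} and of Frazier and Jawerth~\cite{FJ}. Write
\[
 a_\psi:=t_\psi^{-1}|\ip f\psi|\,\mu(B_\psi)^{-1/2},\qquad
 S_k:=\Big(\sum_{l\ge k}\sum_{\psi\in\Psi_l}a_\psi^21_{B_\psi}\Big)^{1/2}.
\]

\begin{lemma}\label{lem:analysis}
For $f\in L^1_{\rm loc}$ we have $\|S_0\|_p\lesssim\|f^\sharp\|_p$.
\end{lemma}

\begin{proof}
Put $H:=(M(f^\sharp)^{1/2})^2$, so that $\|H\|_p\lesssim\|f^\sharp\|_p$. We may assume this is finite. Fix a wavelet of level $k$, with ball $B$. Let
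\[
 \lambda:=16\Big(\fint_B(f^\sharp)^{1/2}\,d\mu\Big)^2,\qquad G:=\{x\in B:f^\sharp(x)\le\lambda\}.
\]
Then $\mu(G)\ge\frac34\mu(B)$, and $\lambda\le16H$ on $B$. For $N>k$, let $\A$ be the finite set of wavelets $\psi$ with level in $[k,N)$ and $2B_\psi\cap G\ne\emptyset$. Put $f':=\sum_{\psi\in\A}\ip f\psi\psi$. This function is supported in a fixed dilate of $B$.

We claim that $|\nabla f'|\lesssim\lambda$ almost everywhere. By \eqref{eq:coef}, each single term satisfies this bound. Let $\rho:=\dist(x,G)$, and consider the wavelets with level in $[k,N)$ and $x\in B_\psi$. Those with $t_\psi>\rho/15$ all belong to $\A$, and those with $t_\psi\le\rho/45$ do not. So, up to boundedly many single terms,
\[
 \nabla f'(x)=\nabla P_lf(x)-\nabla P_kf(x),
\]
where either $l=k$, or $l>k$ and $\rho\lesssim t_l$. In the second case \eqref{eq:Pk} bounds both gradients by a multiple of $f^\sharp$ at a point of $G$. The claim follows.

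Theorem~\ref{thm:L2} gives $\B(f')\lesssim\lambda^2\mu(B)$. Every $\psi$ with level in $[k,N)$ whose ball meets $G$ belongs to $\A$. Letting $N\to\infty$, we obtain $\int_GS_k^2\,d\mu\lesssim\lambda^2\mu(B)$. So there is a constant $C$ such that, for every $k$ and $\psi\in\Psi_k$, the set
\[
 U_\psi:=\{x\in B_\psi:S_k(x)\le CH(x)\}
\]
has measure at least $\mu(B_\psi)/2$. Given $x$, consider the least level of a wavelet $\psi$ with $x\in U_\psi$. This shows that $\sum_\psi a_\psi^21_{U_\psi}(x)\le C^2H(x)^2$. Lemma~\ref{lem:FS} completes the proof.
\end{proof}

\begin{lemma}\label{lem:synthesis}
For every finite combination $f$ of wavelets, $\|f\|_{M^{1,p}}\lesssim\|S_0\|_p$.
\end{lemma}

\begin{proof}
Fix one realization of $\D$. For $Q\in\D_k$ put $B_Q:=B(z_Q,6t_k)$. These balls decrease with the cubes. Define
\[
 L_Q:=\Lip(P_kf;B_Q),\qquad f^*(x):=\sup_{Q\ni x}L_Q,\qquad H:=(MS_0^{1/2})^2 .
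\]
The function $f^*$ is bounded and has bounded support. We claim that for $\lambda,\gamma>0$,
\begin{equation}\label{eq:goodlambda}
 \mu\{f^*>2\lambda,\ H\le\gamma\lambda\}\lesssim\gamma^2\mu\{f^*>\lambda\}.
\end{equation}

The set $\{f^*>\lambda\}$ is the union of the maximal cubes with $L_Q>\lambda$. Let $Q\in\D_k$ be one of them. Then $k\ge1$, because $P_0f=0$. Put $G:=\{x\in Q:H(x)\le\gamma\lambda\}$. Let $\A$ consist of the wavelets of level at least $k-1$ with $\dist(B_\psi,G)\le9t_\psi$, and let $f':=\sum_{\psi\in\A}\ip f\psi\psi$.

For $\psi\in\A$, the average of $S_0^{1/2}$ over $B_\psi$ is $\lesssim(\gamma\lambda)^{1/2}$. So $S_0\le C\gamma\lambda$ on at least half of $B_\psi$. All these balls lie in a fixed dilate $B'$ of $B_Q$. By Theorem~\ref{thm:L2},
\[
 \|\nabla f'\|_2^2\lesssim\sum_{\psi\in\A}a_\psi^2\mu(B_\psi)\le2\int_{B'\cap\{S_0\le C\gamma\lambda\}}S_0^2\,d\mu\lesssim\gamma^2\lambda^2\mu(Q).
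\]
Let $x\in G$ lie in a cube $Q'\in\D_l$ with $l\ge k$. On $B_{Q'}$ we have $P_lf=P_{k-1}f+P_lf'$. The first term is $\lambda$-Lipschitz there, by the maximality of $Q$. By \eqref{eq:Pk} and \eqref{eq:PI}, it follows that
\[
 f^*\le\lambda+C(M|\nabla f'|^2)^{1/2}\quad\text{on }G.
\]
The weak type inequality for $M$ now gives \eqref{eq:goodlambda}. Integrating \eqref{eq:goodlambda} with a small $\gamma$ yields $\|f^*\|_p\lesssim\|H\|_p\lesssim\|S_0\|_p$.

Finally, $|f-P_kf|\lesssim t_kS_0$ pointwise, and in particular $|f|\lesssim S_0$. If $t_{k+1}\le d(x,y)<t_k$ with $k\ge0$, then
\[
 |f(x)-f(y)|\lesssim d(x,y)\big(f^*(x)+S_0(x)+S_0(y)\big).
\]
The same inequality holds for $d(x,y)\ge1$, since $|f|\lesssim S_0$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The functions in $\Phi_0$ are Lipschitz at scale one, and their supports have bounded overlap. So their contribution to $Sf$ has $L^p$ norm $\lesssim\|f\|_p$. Conversely, it controls the $M^{1,p}$ norm of the corresponding part of the expansion. Lemma~\ref{lem:analysis} and \eqref{eq:sharp} now give $\|Sf\|_p\lesssim\|f\|_{M^{1,p}}$. Lemma~\ref{lem:synthesis} gives the reverse inequality for finite combinations of elements of $\Psi$.

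Suppose $f\in L^1_{\rm loc}$ and $Sf\in L^p$. By the last inequality and dominated convergence, the series $\sum_\psi\ip f\psi\psi$ converges unconditionally in $M^{1,p}$ to a function $\tilde f$, with $\|\tilde f\|_{M^{1,p}}\lesssim\|Sf\|_p$. The functions $f$ and $\tilde f$ have the same coefficients, so $P_kf=P_k\tilde f$ for all $k$. The operators $P_k$ are local, are uniformly bounded on $L^1$, and converge to the identity on Lipschitz functions. Hence they converge to the identity in $L^1_{\rm loc}$, and $f=\tilde f$. The statement about $N^{1,p}$ follows from the identification recalled in Section~\ref{sec:setup}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
Any finite sum $\sum\pm\ip{\cdot}\psi\psi$ is a contraction on $L^2$. Its kernel $\mathcal K$ is symmetric, and by Theorem~\ref{thm:wavelets}(i) it satisfies
\[
 \int_{d(x,y)>2d(y,y')}|\mathcal K(x,y)-\mathcal K(x,y')|\,d\mu(x)\lesssim\sum_{k:\ 30t_k\ge d(y,y')}\frac{d(y,y')}{t_k}\lesssim1 .
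\]
By~\cite{CW}, these operators are uniformly bounded on $L^p$ for $1<p<\infty$. So $\Psi$ is an unconditional basis of $L^p$. Since $\|\psi\|_2=1$ and $|\psi|\lesssim\mu(B_\psi)^{-1/2}$, we have $|\psi|\simeq\mu(B_\psi)^{-1/2}$ on a fixed fraction of $B_\psi$. Khintchine's inequality and Lemma~\ref{lem:FS} therefore give
\[
 \Big\|\sum c_\psi\psi\Big\|_p\simeq\Big\|\Big(\sum c_\psi^2\frac{1_{B_\psi}}{\mu(B_\psi)}\Big)^{1/2}\Big\|_p .
\]
By Theorem~\ref{thm:main}, $T$ is an isomorphism of $M^{1,p}$ onto $L^p$. It acts on coefficients in the same way for every $p$, so the interpolation identity follows from the one for $L^p$ spaces.
\end{proof}

\end{document}
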